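\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\rn{{\rr}^n}
\def\ez{\varepsilon}
\def\lz{\lambda}
\DeclareMathOperator*{\esup}{esssup}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absolute minimizers in all dimensions]{Differentiability and $C^{1,\alpha}$-regularity of absolute minimizers for convex Hamiltonians in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$, and let $H$ be a convex coercive Hamiltonian on $\rn$ that is not constant on any line segment. Fa, Wang and Zhou showed that absolute minimizers for $H$ have linear blow-ups, and are $C^1$ when $n=2$. We prove in every dimension that they are differentiable everywhere if $H\in C^{1,1}_{\rm loc}$, or if $H$ is the $l_\sigma$-norm with $3/2<\sigma<\infty$. We also prove that they are $C^{1,\alpha}$ near any point where some blow-up has a slope near which $H$ is $C^2$ with positive definite Hessian. The exponent $\alpha$ depends neither on $H$ nor on $n$, which is new even for infinity harmonic functions. If $H$ is $C^2$ with positive definite Hessian away from its minimum point, then $C^1$-regularity and the Liouville property follow in all dimensions.
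\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $H\in C^0(\rn)$ be convex and coercive. Following Aronsson \cite{a65,a67}, a locally Lipschitz function $u$ on a domain $\Omega\subset\rn$ is an absolute minimizer for $H$, written $u\in AM_H(\Omega)$, if
$$\esup_V H(Du)\le \esup_V H(Dv)$$
for every open $V\Subset\Omega$ and every $v\in W^{1,\infty}_{\rm loc}(V)\cap C(\overline V)$ that agrees with $u$ on $\partial V$. For $H(p)=|p|^2$ these are the infinity harmonic functions, by Jensen \cite{j}.

Let $\mathscr Du(x)$ be the set of $e\in\rn$ such that, along some sequence $r_j\to0$,
\begin{equation}\label{blow}
\frac{u(x+r_jy)-u(x)}{r_j}\longrightarrow e\cdot y\quad\mbox{uniformly for } y\in B(0,1).
\end{equation}
The linear approximation property says that every sequence $r_j\to0$ has a subsequence of this kind. It is due to Crandall--Evans \cite{ce} for $|p|^2$, and to Wang--Yu \cite{wy} for uniformly convex $H\in C^2$. Fa--Wang--Zhou \cite{fwz} proved it under the condition

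\smallskip
\noindent({\bf A}) $H$ is not constant on any line segment,
\smallskip

\noindent which they showed to be necessary. For $n=2$ they deduced $C^1$-regularity and a Liouville property, extending Savin \cite{s} and \cite{wy}. For infinity harmonic functions in the plane, Evans--Savin \cite{es08} obtained a H\"older continuous gradient, and a preprint of Xu \cite{xu} gives the sharp exponent $1/3$.

Less is known for $n\ge3$. Evans--Smart \cite{es11} proved that infinity harmonic functions are differentiable everywhere. Fa--Miao--Zhou \cite{fmz} extended this to $H$ that are locally strongly convex and $C^{1,1}$. They asked how far this assumption can be weakened, and singled out the $l_\sigma$-norms with $1<\sigma<2$; the question for $l_\sigma$-norms is also raised in \cite{fwz}. A recent preprint of OpenAI \cite{o} proves that infinity harmonic functions are $C^{1,\alpha_n}$, with an exponent depending on $n$. We know of no $C^1$ theorem for $n\ge3$ and non-quadratic $H$.

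Our first result upgrades linear approximation to differentiability, without strong convexity. For a symmetric matrix $Z$ write $Z[\xi]=Z\xi\cdot\xi$, and consider the condition

\smallskip
\noindent({\bf A1}) $H\in C^1(\rn)$, and there is a convex $G\in C^2(\rn)$ with $G(z)/|z|\to\infty$ as $|z|\to\infty$ such that, for every $R>0$,
$$D^2G(z)\big[DH(p)-DH(DG(z))\big]\le C_R|p-DG(z)|^2\quad\mbox{for }|z|,|p|\le R.$$
Every $H\in C^{1,1}_{\rm loc}(\rn)$ satisfies ({\bf A1}), with $G(z)=|z|^2/2$.

\begin{thm}\label{main1}
For $n\ge2$, if $H$ is convex and coercive and satisfies {\rm({\bf A})} and {\rm({\bf A1})}, then

\noindent{\rm({\bf B})} every $u\in AM_H(\Omega)$ is differentiable at every point of $\Omega$.
\end{thm}

Let $\mathcal R_H$ be the set of $p$ such that $H$ is $C^2$ near $p$ and $D^2H(p)$ is positive definite. Under ({\bf A}), $H$ has a unique minimum point $p_*$.

\begin{thm}\label{main2}
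There is an absolute constant $\alpha>0$ with the following property. Let $n\ge2$, and let $H$ be convex and coercive and satisfy {\rm({\bf A})}. If $u\in AM_H(\Omega)$ and $\mathscr Du(x)\cap\mathcal R_H\ne\emptyset$, then $u$ is $C^{1,\alpha}$ in a neighborhood of $x$. If moreover $\mathcal R_H\supset\rn\setminus\{p_*\}$, then

\noindent{\rm({\bf C})} every $u\in AM_H(\Omega)$ belongs to $C^1(\Omega)$;

\noindent{\rm({\bf D})} every $u\in AM_H(\rn)$ with $|u(x)|\le C(1+|x|)$ is affine.

\noindent If $\mathcal R_H=\rn$, then

\noindent{\rm({\bf E})} every $u\in AM_H(B(0,1))$ with $|u|\le M$ satisfies $\|u\|_{C^{1,\alpha}(B(0,1/2))}\le C(H,M)$.
\end{thm}

Composing $H$ with a strictly increasing continuous function does not change its absolute minimizers. We may therefore apply the theorems to a power of a norm.

\begin{cor}\label{cor1}
Let $n\ge2$ and let $H$ be a strictly convex norm. If its unit sphere is $C^{1,1}$, then {\rm({\bf B})} holds. If its unit sphere is $C^2$ with positive Gauss curvature, then {\rm({\bf C})} and {\rm({\bf D})} hold. If $H$ is Euclidean, then {\rm({\bf E})} holds; thus infinity harmonic functions are locally $C^{1,\alpha}$ with $\alpha$ independent of $n$.
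\end{cor}

\begin{cor}\label{cor2}
Let $n\ge2$, let $H$ be the $l_\sigma$-norm with $1<\sigma<\infty$, and let $u\in AM_H(\Omega)$. Then $u$ is $C^{1,\alpha}$ near every $x$ such that some $e\in\mathscr Du(x)$ has no zero coordinate. If $\sigma>3/2$, then $u$ is differentiable everywhere.
\end{cor}

\begin{rem}
a) Theorem \ref{main1} contains the differentiability theorem of \cite{fmz}. Theorem \ref{main2} carries the planar theorem of \cite{wy} to all dimensions and adds a H\"older estimate. It also contains the main theorem of \cite{o}.

b) We do not settle whether ({\bf A}) alone implies ({\bf B}), ({\bf C}) or ({\bf D}) when $n\ge3$. In particular, everywhere differentiability for the $l_\sigma$-norms with $1<\sigma\le3/2$ is left open.

c) Our exponent $\alpha$ is very small, and the constant in ({\bf E}) may depend on $n$. Aronsson's function $|x_1|^{4/3}-|x_2|^{4/3}$ from \cite{a84} shows that $\alpha$ cannot exceed $1/3$.
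\end{rem}

\subsection{Outline of ideas of proofs}

Theorem \ref{main1} follows from Theorem \ref{flat}, a flatness estimate in the spirit of \cite{es11}. The auxiliary term $(u-e\cdot x)^2$ is taken from that paper. Instead of differentiating a regularized equation, we double variables as in Ishii--Lions \cite{il}, and we also maximize over the step size. The penalization is built from $G$, so it can degenerate where $D^2H$ is unbounded.

For Theorem \ref{main2} we use the anisotropic blow-up of \cite{es08}, which leads to the equation $D^2v[(D_xv,1)]=0$. It is shown in \cite{o} that an entire solution is affine if it admits uniform affine fits at \emph{all} scales. The fits at small scales come there from a three-point estimate for $u$, whose proof uses the linearity of $DH$.

We borrow several ideas from \cite{o}: the sheared fits, the variance-penalized envelope and the fact that it is a subsolution (compare \cite{all}), the shape of the test function in Lemma \ref{local}, and the plan of playing an extremal envelope gap against monotone slopes. No result of \cite{o} is used. The new points are these.
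\begin{enumerate}
\item[(a)] Our Liouville theorem, Theorem \ref{liou}, assumes fits at large scales only, and lets their quality deteriorate like a power. So no information about $u$ at small scales is needed, and $H$ need only be close to quadratic near one slope.
\item[(b)] We add a small multiple of the slope to the envelope gap and apply the maximum principle to the sum. This replaces the random walk and the compactness arguments in the Liouville proof of \cite{o}, and it makes the exponent independent of $n$.
\end{enumerate}

\section{Preliminaries}

From now on $H$ is convex and coercive and satisfies ({\bf A}). For $k\ge\min H$, the cone function is $C_k(h)=\max\{p\cdot h:H(p)\le k\}$.

The first lemma is taken from Armstrong--Crandall--Julin--Smart \cite[Theorem 4.8 and Appendix A]{acjs}, after moving $p_*$ to the origin. Part (ii) is the usual consequence of their characterization of absolute minimizers by comparison with cones.

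\begin{lem}\label{basic}
Let $u\in AM_H(\Omega)$.
\begin{enumerate}
\item[(i)] Let $V\Subset\Omega$ be open and $x\in V$. If $u(y)-u(x)\le C_k(y-x)$ for $y\in\partial V$, then the same holds for $y\in V$.
\item[(ii)] Locally bounded subsets of $AM_H(\Omega)$ are locally equi-Lipschitz, and $AM_H(\Omega)$ is closed under locally uniform convergence.
\item[(iii)] Let $\phi\in C^2$, and let $H$ be differentiable at $D\phi(x)$. If $u-\phi$ has a local maximum at $x$, then $D^2\phi(x)[DH(D\phi(x))]\ge0$. The reverse inequality holds at a local minimum.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Theorem 1.1]{fwz}}]\label{lap}
Let $u\in AM_H(\Omega)$ and $x\in\Omega$. Every sequence $r_j\to0$ has a subsequence along which \eqref{blow} holds for some $e$. Moreover, $H$ is constant on $\mathscr Du(x)$.
\end{lem}

In particular, $u$ is differentiable at $x$ if $\mathscr Du(x)$ is a single point. We also need the theorem of sums, in which $\overline J^{2,+}$ denotes the closed superjet.

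\begin{lem}[{\cite[Theorem 3.2]{cil}}]\label{sums}
Let $f_1,\dots,f_k$ be upper semicontinuous, let $\varphi\in C^2$, and suppose that $\sum_if_i(z_i)-\varphi(z_1,\dots,z_k)$ has a local maximum at $z$. Then for every $\ez>0$ there are symmetric matrices $Z_i$ such that $(D_{z_i}\varphi(z),Z_i)\in\overline J^{2,+}f_i(z_i)$ and
$${\rm diag}(Z_1,\dots,Z_k)\le D^2\varphi(z)+\ez (D^2\varphi(z))^2.$$
\end{lem}

\section{Proofs of Theorem \ref{flat} and Theorem \ref{main1}}

Assume ({\bf A1}). Let $\Phi=G^*$ be the convex conjugate of $G$, which is finite and continuous. For $e\in\rn$ put
$$\Sigma_e=\{p\in\rn: DH(p)\cdot(p-e)=0\}.$$
By convexity $H\le H(e)$ on $\Sigma_e$, so $\Sigma_e$ is a compact set containing $e$. If $p\in\Sigma_e$ and $H(p)=H(e)$, then $H$ is constant on $[p,e]$. Hence, by ({\bf A}),
\begin{equation}\label{sigma}
H<H(e)\quad\mbox{on }\Sigma_e\setminus\{e\}.
\end{equation}

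\begin{thm}\label{flat}
Let $e\in\rn$, $M>0$ and $A>\max_{\Sigma_e}\Phi$. There is $\delta>0$ such that, if $u\in AM_H(B(0,1))$ is $M$-Lipschitz and $|u(x)-e\cdot x|\le\delta$ in $B(0,1)$, then $\Phi(e')\le A$ for all $e'\in\mathscr Du(0)$.
\end{thm}

\begin{proof}
In this proof $C$ does not depend on $u$ or $\delta$. Put $w=u-e\cdot x$ and $\gamma=A-\Phi(e)>0$, and let $\delta\le\min\{1,\gamma/2\}$. Fix $\Gamma>0$ with $M|z|-G(z)-A+1\le\Gamma/4$ for all $z$. For $x,y\in\overline{B(0,1)}$ and $0<s\le1$, write $z=(x-y)/s$ and
$$\Psi(x,y,s)=u(x)-u(y)-sG(z)-s\Big(A+\Gamma|x|^2-\frac{w(x)^2}{\delta}\Big).$$
It suffices to show that $\Psi\le0$ when $\delta$ is small. Indeed, take $x=0$ and $y=-sz$, and let $s\to0$ along a suitable sequence. This gives $e'\cdot z-G(z)\le A$ for every $z$.

Suppose that $\sup\Psi>0$. We have the two bounds
$$\Psi\le s\big(M|z|-G(z)-A+1-\Gamma|x|^2\big),\qquad \Psi\le2\delta-\frac{s\gamma}2.$$
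So wherever $\Psi>0$ we have $|x|\le1/2$, $|z|\le C$, $\Psi\le Cs$ and $s\le4\delta/\gamma$. For small $\delta$, therefore, $\Psi$ attains its maximum at an interior point $(x,y,s)$ with $0<s\le1/4$. Put $p'=DG(z)$. The equation $\partial_s\Psi=0$ reads
\begin{equation}\label{level}
\Phi(p')=z\cdot p'-G(z)=A+\Gamma|x|^2-\frac{w(x)^2}\delta\ge A-\delta.
\end{equation}

Now freeze $s$, and let $\Theta(w)=w+sw^2/\delta$, so that $|\Theta'-1|\le2s$ on $[-\delta,\delta]$. Apply Lemma \ref{sums} to $e\cdot x+\Theta(w(x))$ and $-u(y)$, with the test function $sG((x-y)/s)+s\Gamma|x|^2$. By the chain rule for jets, we obtain $(p,Z)\in\overline J^{2,+}u(x)$ and $(p',Z')\in\overline J^{2,-}u(y)$ such that
$$\Theta'(w(x))(p-e)=p'-e+2s\Gamma x,$$
and, for $q=DH(p)$ and $q'=DH(p')$,
$$\Theta'(w(x))Z[q]+\frac{2s}\delta\big(q\cdot(p-e)\big)^2-Z'[q']\le\frac1sD^2G(z)[q-q']+2s\Gamma|q|^2+o(1).$$
Here $o(1)\to0$ as the parameter $\ez$ of Lemma \ref{sums} tends to $0$.

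The first relation gives $|p-p'|\le Cs$. Lemma \ref{basic} (iii) gives $Z[q]\ge0\ge Z'[q']$. By ({\bf A1}), the second relation therefore yields
$$\big(DH(p)\cdot(p-e)\big)^2\le C\delta .$$
If this happened for a sequence $\delta\to0$, then $p$ and $p'$ would accumulate at a common point of $\Sigma_e$. By \eqref{level}, $\Phi\ge A$ at that point, contrary to the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $e\ne e'$ both lie in $\mathscr Du(x_0)$. By Lemma \ref{lap}, $H(e)=H(e')$. By \eqref{sigma} and convexity, $e'$ is not in the convex hull of $\Sigma_e$. So there is $\nu$ with $\nu\cdot e'>\max_{p\in\Sigma_e}\nu\cdot p$.

The function $G(\cdot-k\nu)$ also satisfies ({\bf A1}), and its conjugate is $\Phi(p)+k\nu\cdot p$. Taking $k$ large, we may thus assume that $\Phi(e')>A>\max_{\Sigma_e}\Phi$ for some $A$. The rescalings in \eqref{blow} that converge to $e\cdot y$ are equi-Lipschitz, and each has $e'$ as a blow-up slope at $0$. Theorem \ref{flat} now gives $\Phi(e')\le A$, a contradiction.
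\end{proof}

\section{Analytic properties of the limit equation}\label{sec4}

In this section and the next, $c$ and $C$ are positive absolute constants. In particular they do not depend on $n$. We write $X=(x,t)\in\rn\times\rr$ and study viscosity solutions of
\begin{equation}\label{model}
D^2v[(D_xv,1)]=0\quad\mbox{in }\rn\times\rr.
\end{equation}
Subsolutions satisfy ``$\ge0$'' for test functions touching from above. All sub- and supersolutions below are locally bounded and satisfy
\begin{equation}\label{subq}
\sup_{|t|\le T}|v(x,t)|=o(|x|^2)\quad\mbox{as }|x|\to\infty,\mbox{ for every }T>0.
\end{equation}

\subsection{Slopes and fits}
For continuous $v$ and $\ell>0$ define
$$S^\pm_\ell(X)=\max_{q\in\rn}\Big\{\pm\frac{v(X\pm\ell(q,1))-v(X)}\ell-\frac{|q|^2}2\Big\}.$$
A maximizing $q$ is called an extremal velocity. The next lemma is the analogue of the convexity criterion of \cite{acjs} and of the increasing slope estimate of \cite{ceg}.

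\begin{lem}\label{convex}
{\rm(i)} If $v$ is an upper semicontinuous subsolution, then
$$g(\ell)=\max_y\Big\{v(x+y,t+\ell)-\frac{|y|^2}{2\ell}\Big\}$$
is convex on $(0,\infty)$, and $g(0+)\le v(X)$. If $v$ is a lower semicontinuous supersolution, then $\min_y\{v(x-y,t-\ell)+|y|^2/(2\ell)\}$ is concave in $\ell$, with limit at least $v(X)$ as $\ell\to0$.

{\rm(ii)} If $v$ is a continuous solution, then $S^\pm_\ell(X)$ is continuous in $X$ and nondecreasing in $\ell$. If $q$ is extremal for $S_1^+(O)$, then $S^+_\eta(O+(q,1))\ge S_1^+(O)$ for all $\eta>0$.
\end{lem}

\begin{proof}
(i) By \eqref{subq}, $g$ is upper semicontinuous and the maximizers tend to $0$ with $\ell$. So $\limsup_{\ell\to0}g\le v(X)$. If $g$ were not convex, $g-\mu$ would have a local maximum for some smooth $\mu$ with $\mu''<0$. Then $|y|^2/(2\ell)+\mu(\ell)$ would be an upper test function for $v$. Its first term is linear in the direction $(y/\ell,1)$, so the operator in \eqref{model} would equal $\mu''<0$, a contradiction. The second statement is symmetric.

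(ii) Continuity follows from \eqref{subq}, and monotonicity from (i). Put $S=S_1^+(O)$, $Y=O+(q,1)$ and $Y_\ell=Y-\ell(q,1)$ for $0<\ell<1$. Monotonicity gives $v(Y_\ell)-v(O)\le(1-\ell)(S+|q|^2/2)$, and equality holds for $\ell=0$. Hence $S^+_\eta(Y_\ell)\ge S^+_\ell(Y_\ell)\ge S$ for $\ell\le\eta$. Let $\ell\to0$.
\end{proof}

In the rest of Sections \ref{sec4} and \ref{sec5}, $v$ is a continuous solution. We call $(p,a)\in\rn\times\rr$ a \emph{$\lz$-fit of radius $r$ at $X$} if
\begin{equation}\label{fit}
\Big|v(x+y,t+\ell)-v(X)-p\cdot y-\Big(a-\frac{|p|^2}2\Big)\ell\Big|\le\lz r+\frac{|y-\ell p|^2}{4r}
\end{equation}
for all $y\in\rn$ and $|\ell|\le r$. Let $\Lambda(r)\in[0,\infty]$ be the least $\lz$ such that every point has a $\lz$-fit of radius $r$. Note that \eqref{subq} holds if $\Lambda(r)$ is finite for all $r$.

For $\tau>0$ define the envelope and its gap by
$$W_\tau(X)=\sup\sum_i\omega_i\Big(v(x+y_i,t)-\frac{|y_i|^2}{2\tau}\Big),\qquad E_\tau=W_\tau-v\ge0.$$
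The supremum is over finite families with $\omega_i>0$, $\sum\omega_i=1$ and $\sum\omega_iy_i=0$. Let $m(\tau)$ be the larger of the two numbers $\sup_X E_\tau(X)$ computed for $v$ and for $-v(-X)$.

Direct substitution shows that three operations preserve \eqref{model}.
\begin{itemize}
\item \emph{Change of frame.} Given $X_0$ and $(p_0,a_0)$, pass to
$$v(x_0+y+\ell p_0,t_0+\ell)-v(X_0)-p_0\cdot y-\big(a_0+|p_0|^2/2\big)\ell.$$
This subtracts $(p_0,a_0)$ from all fits, $p_0$ from extremal velocities and $a_0$ from $S^\pm_\ell$. It preserves $E_\tau$, $\Lambda$ and $m$. In \emph{the frame of a fit}, that fit is $(0,0)$ and $v$ vanishes at its center.
\item \emph{Scaling by $(\lz,r)$.} Pass to $v(\sqrt\lz\,rx,rt)/(\lz r)$. Then $\Lambda(R)$ becomes $\Lambda(rR)/\lz$, $S^\pm_\ell$ becomes $S^\pm_{r\ell}/\lz$, and $E_\tau$ becomes $E_{r\tau}/(\lz r)$.
\item \emph{Reflection.} Pass to $-v(-X)$. This preserves $\Lambda$ and $m$.
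\end{itemize}

\begin{lem}\label{fits}
Let $(p,a)$ be a $\lz$-fit of radius $r$ at $X$.
\begin{enumerate}
\item[(i)] It is a $(\lz r/r')$-fit of every radius $r'\le r$; thus $r\Lambda(r)$ is nondecreasing. Moreover $|S^\pm_r(X)-a|\le\lz$, and extremal velocities for $S^\pm_r(X)$ satisfy $|q-p|^2\le8\lz$.
\item[(ii)] Let $(p',a')$ be a $\lz$-fit of radius $r'\in[r/2,r]$ at $X+(y,\ell)$, where $|\ell|\le r/2$ and $|y-\ell p|\le\sqrt\lz\,r$. Then $|p-p'|^2+|a-a'|\le C\lz$.
\item[(iii)] Suppose that $\lz\ge1\ge r$, that $\Lambda(R)\le\lz\max\{1,R^{1/4}\}$ for $R\ge r$, and that $(0,0)$ is a $\lz$-fit of radius $1$ at $(0,t_0)$ with $|t-t_0|\le2$. Then
$$|p|+|a|\le C(\lz)\big((1+|x|)^{1/4}+\log(1/r)\big),$$
where $C(\lz)$ depends only on $\lz$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is immediate in the frame of the fit. For (ii), use that frame and scale so that $\lz=r=1$. Testing the second fit with the increments $(h,0)$, $|h|\le1$, bounds $p'$. Testing it with $(0,1/2)$ then bounds $a'$.

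For (iii), apply (ii) repeatedly at $(0,t_0)$. The fits $(p_j,a_j)$ of radius $2^j$ there satisfy $|p_j|^2+|a_j|\le C(\lz)2^{j/4}$. When $2^j$ is a large multiple of $1+|x|$, (ii) lets us move the center to $X$. Then halve the radius until it reaches $r$. The steps down to radius $1$ cost $C(\lz)2^{j/4}$ in total, and each later step costs $C(\lz)$.
\end{proof}

\subsection{Properties of the envelope}

\begin{lem}\label{env}
\begin{enumerate}
\item[(i)] $W_\tau(X)$ is continuous in $(X,\tau)$ and nondecreasing in $\tau$. The supremum is attained by some family $(\omega_i,y_i)$, and there is $p\in\rn$ such that
\begin{equation}\label{supp}
v(x+y,t)\le W_\tau(X)+p\cdot y+\frac{|y|^2}{2\tau}\quad\mbox{for all $y$, with equality at each }y_i.
\end{equation}
\item[(ii)] $m(\tau)\le\tau\Lambda(\tau)$, and $E_\tau\to0$ locally uniformly as $\tau\to0$.
\item[(iii)] For every $X$ there is $p$ with $|v(x+y,t)-v(X)-p\cdot y|\le5m(\tau)+|y|^2/\tau$ for all $y$.
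\end{enumerate}
\end{lem}

\begin{proof}
The function $W_\tau(x,t)-|x|^2/(2\tau)$ is the concave envelope in $x$ of $v(x,t)-|x|^2/(2\tau)$. The latter is continuous and tends to $-\infty$ superlinearly. So the supremum is attained with at most $n+1$ points, and these lie on a supporting plane of the envelope. This is \eqref{supp}. By \eqref{subq}, $p$ and the $y_i$ are locally bounded in $(X,\tau)$, which gives continuity. Monotonicity in $\tau$ is clear.

The first claim in (ii) follows from \eqref{fit} with $\ell=0$. For the second, given $\gamma>0$, we have $|v(x+y,t)-v(X)|\le\gamma+A|y|^2$ for some $A$, locally uniformly in $X$. Hence $E_\tau\le\gamma$ for $\tau\le1/(2A)$.

For (iii), \eqref{supp} and its reflection give $p$ and $p'$ with
$$p'\cdot y-m(\tau)-\frac{|y|^2}{2\tau}\le v(x+y,t)-v(X)\le p\cdot y+m(\tau)+\frac{|y|^2}{2\tau}.$$
Taking $y=\tau(p'-p)/2$ shows that $|p-p'|^2\le8m(\tau)/\tau$. Young's inequality completes the proof.
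\end{proof}

In the next lemma the parameter of the envelope equals the time coordinate.

\begin{lem}\label{maxp}
Let $\eta\ge0$ and $\varphi=\varphi(y,b,\tau)\in C^2$. If
$$W_\tau(y,\tau)-v(y-b,\tau-\eta)-\varphi(y,b,\tau)$$
has a local maximum at a point with $\tau>0$, then at that point
$$D^2\varphi[(\dot y,\dot b,1)]\ge0,\qquad\mbox{where }\ \dot b=D_y\varphi,\quad\dot y=D_y\varphi+D_b\varphi.$$
\end{lem}

\begin{proof}
Fix the weights $\omega_i$ of a family attaining $W_\tau(y,\tau)$, and write $\bar z=\sum\omega_iz_i$. The function
$$\sum_i\omega_iv(z_i,\tau)-v(x,\tau-\eta)-\frac1{2\tau}\sum_i\omega_i|z_i-\bar z|^2-\varphi(\bar z,\bar z-x,\tau)$$
has a local maximum at $z_i=y+y_i$, $x=y-b$. Subtract a quartic term to make this maximum strict. Replace $v(z_i,\tau)$ by $v(z_i,t_i)$ with new variables $t_i$, and subtract $j\sum_i(t_i-\tau)^2$. The resulting function has local maxima that converge to the given point as $j\to\infty$.

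Apply Lemma \ref{sums} at these maxima. Up to errors $o(1)$ as $j\to\infty$, the spatial gradients in the jets of $v$ are
$$p_i=\frac{z_i-\bar z}\tau+D_y\varphi+D_b\varphi\ \mbox{ at }(z_i,t_i),\qquad p_0=D_b\varphi\ \mbox{ at }(x,\tau-\eta).$$
Move each $(z_i,t_i)$ with velocity $(p_i,1)$, and move $(x,\tau)$ with velocity $(p_0,1)$. By \eqref{model}, and letting $\ez\to0$ in Lemma \ref{sums}, the total test function has a nonnegative second derivative along this motion.

The penalty on the times is constant along the motion. The quartic term contributes $o(1)$. So does the variance term, because $z_i-\bar z$ has velocity $(z_i-\bar z)/\tau+o(1)$. Finally, $\bar z$ and $\bar z-x$ have velocities $\dot y+o(1)$ and $\dot b+o(1)$. Let $j\to\infty$.
\end{proof}

We shall apply this to the function
\begin{equation}\label{F}
F(\tau)=\sup_y\big\{E_\tau(y,\tau)+\eta S^-_\eta(y,\tau)-\ez|y|^2\big\},\qquad\eta,\ez>0.
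\end{equation}
The expression in braces is the maximum over $b$ of
$$W_\tau(y,\tau)-v(y-b,\tau-\eta)-\frac{|b|^2}{2\eta}-\ez|y|^2.$$
Suppose that $\mu\in C^2$, that $F-\mu$ has a local maximum at $\tau>0$, and that the supremum in \eqref{F} is attained at $y$. Let $q$ be extremal for $S^-_\eta(y,\tau)$. Then Lemma \ref{maxp}, with $b=\eta q$, gives
\begin{equation}\label{Fineq}
-\mu''(\tau)\le\frac{4\ez^2|y|^2}\eta+2\ez|q+2\ez y|^2.
\end{equation}

\section{Proofs of Theorem \ref{liou} and Theorem \ref{main2}: Part I}\label{sec5}

The main step toward Theorem \ref{main2} is the following Liouville property.

\begin{thm}\label{liou}
There is an absolute constant $\beta\in(0,1/4]$ such that every continuous solution of \eqref{model} with $\Lambda(R)=O(R^\beta)$ as $R\to\infty$ is affine.
\end{thm}

We deduce it from three lemmas, which are proved in Section \ref{sec51}.

\begin{lem}\label{mono}
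If $\Lambda(R)=O(R^{1/4})$ as $R\to\infty$, then $m(\tau)/\tau$ is nondecreasing.
\end{lem}

\begin{lem}\label{gapfit}
There is an absolute constant $C_0\ge1$ such that the following holds for $0<\beta\le1/4$. If $\Lambda(R)=O(R^\beta)$ as $R\to\infty$, and $m(\tau)\le\tau\max\{1,\tau^\beta\}$ for all $\tau>0$, then $\Lambda(R)\le C_0\max\{1,R^\beta\}$ for all $R>0$.
\end{lem}

\begin{lem}\label{drop}
Assume that
\begin{equation}\label{norm}
\Lambda(R)\le C_0\max\{1,R^{1/4}\}\ \mbox{ for }R>0,\qquad m(\tau)\le\tau\ \mbox{ for }0<\tau\le1.
\end{equation}
If $0<s\le1$ and $E_s(Y)>s/2$, then $S^-_s(Y)\le S^-_1(Y)-c\log(1/s)+C$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{liou}]
Let $N$ be a large absolute constant, to be fixed below. The constants $c,C$ do not depend on $N$. Put
$$s=e^{-N},\qquad\beta=\eta=\frac sN,\qquad\ez=\frac\eta{N^3}.$$
If $m\equiv0$, then Lemma \ref{gapfit} and scaling give $\Lambda\equiv0$. By Lemma \ref{fits} (ii), the $0$-fits of all radii at one point then coincide, and $v$ is affine. So suppose that $m(\tau_0)>0$ for some $\tau_0$.

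\smallskip
\noindent{\it Step 1. Normalization.}
By Lemma \ref{env} (ii), $m(\tau)/\tau^{1+\beta}$ is bounded for $\tau\ge\tau_0$. Choose a scale at which it is close to its supremum over that range, and rescale. By Lemma \ref{mono} we may then assume that
$$m(1)>1-\eta,\qquad m(\tau)\le\tau\max\{1,\tau^\beta\}\quad\mbox{for all }\tau>0.$$
Lemma \ref{gapfit} gives \eqref{norm}. After a reflection and a translation, $E_1(Y_1)>1-\eta$ at $Y_1=(0,1)$. We work in the frame of a $C_0$-fit of radius $1$ at $Y_1$, so that
\begin{equation}\label{vbd}
v(Y_1)=0,\qquad|v(y,t)|\le C_0+|y|^2/4\quad\mbox{for }0\le t\le2.
\end{equation}
Let $F$ be given by \eqref{F}.

\smallskip
\noindent{\it Step 2. Upper bounds for $F$.}
Let $s\le\tau\le2$. Since $\beta=\eta$, we have $E_\tau\le\tau+C\eta$. By Lemma \ref{fits} (i) and (iii), $S^-_1(y,\tau)\le C(1+|y|)^{1/4}$. So Young's inequality gives
\begin{equation}\label{young}
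\eta S^-_1(y,\tau)-\ez|y|^2\le C\eta\sqrt N-\frac\ez2|y|^2.
\end{equation}
As $S^-_\eta\le S^-_1$, it follows that $F(2)\le2+C_1\eta\sqrt N$ for an absolute constant $C_1$.

At a point $(y,s)$ there are two possibilities. Either $E_s\le s/2=s-\eta N/2$, or else $E_s\le s$ and, by Lemma \ref{drop}, $S^-_\eta\le S^-_s\le S^-_1-cN+C$. In both cases \eqref{young} applies. So $F(s)\le s-c_1\eta N$ for large $N$, with an absolute constant $c_1>0$.

\smallskip
\noindent{\it Step 3. A lower bound for $F$.}
Take $\omega_i$, $y_i$ and $p$ from Lemma \ref{env} (i) for $W_1(Y_1)\in(0,1]$. Comparing \eqref{supp} with \eqref{vbd} gives first $|p|\le C$, and then $|y_i|\le C$.

By \eqref{supp}, each $y_i$ maximizes $v(y,1)-|y+p|^2/2$. So $y_i+p$ is extremal for $S_1^+(-p,0)$, and $S_1^+(-p,0)\ge-C$ by \eqref{vbd}. By Lemma \ref{convex} (ii) there are $q_i$ with
$$v(y_i+\eta q_i,1+\eta)\ge v(y_i,1)+\frac\eta2|q_i|^2-C\eta,$$
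and \eqref{vbd} shows that $|\eta q_i|\le C$. Put $\bar q=\sum\omega_iq_i$ and $Y=(\eta\bar q,1+\eta)$. By convexity,
$$\frac{|y_i+\eta(q_i-\bar q)|^2}{1+\eta}\le|y_i|^2+\eta|q_i-\bar q|^2.$$
Using the family $(\omega_i,y_i+\eta(q_i-\bar q))$, we get
$$W_{1+\eta}(Y)\ge W_1(Y_1)+\frac\eta2|\bar q|^2-C\eta.$$
Also $\eta S^-_\eta(Y)\ge v(Y)-v(Y_1)-\eta|\bar q|^2/2$. Adding these gives $F(1+\eta)\ge1-C\eta$.

\smallskip
\noindent{\it Step 4. The contradiction.}
Let
$$\mu(\tau)=\tau-c_1\eta N\frac{2-\tau}{2-s}+C_1\eta\sqrt N+\eta(\tau-s)(2-\tau).$$
By Step 2, $F\le\mu$ at $\tau=s$ and at $\tau=2$. By Step 3, $F(1+\eta)>\mu(1+\eta)$ when $N$ is large. So $F-\mu$ has a positive maximum at some $\tau\in(s,2)$.

Let $y$ and $q$ be as in \eqref{Fineq}. Since $F(\tau)\ge\tau-c_1\eta N$, \eqref{young} gives $\ez|y|^2\le C\eta N$, that is, $|y|\le CN^2$. Lemma \ref{fits} (i) and (iii), with $r=\eta$, give $|q|\le CN$. Now \eqref{Fineq} reads
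$$2\eta\le\frac{C\eta}{N^2}+\frac{C\eta}N,$$
which is false for large $N$.
\end{proof}

\subsection{Proofs of Lemmas \ref{mono}, \ref{gapfit} and \ref{drop}}\label{sec51}

\begin{proof}[Proof of Lemma \ref{mono}]
By scaling and reflection, it suffices to show that $E_s(Y_0)\le s\,m(1)$ for $0<s<1$, assuming that $\Lambda(R)\le R^{1/4}$ for $R\ge1$. Translate so that $Y_0=(0,s)$, and use the frame of a $1$-fit of radius $1$ at $Y_0$. Define $F$ by \eqref{F} with $\ez=\eta^2$.

For $0<\tau\le1$ we have $E_\tau\le m(1)\le1$. By Lemma \ref{fits} and Young's inequality, we also have
\begin{equation}\label{young2}
\eta S^-_\eta(y,\tau)-\ez|y|^2\le C\eta(1+|y|)^{1/4}-\eta^2|y|^2\le C\eta^{6/7}-\frac{\eta^2}2|y|^2.
\end{equation}
Fix $\gamma>0$ and let $\mu(\tau)=m(1)\tau+\gamma(1+\tau(1-\tau))$. For small $\eta$, \eqref{young2} gives $F(1)<\mu(1)$. Together with Lemma \ref{env} (ii), it also gives $\limsup_{\tau\to0}F(\tau)<\mu(0)$.

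If $F>\mu$ somewhere in $(0,1)$, then $F-\mu$ has a positive interior maximum. There $|y|\le C/\eta$ by \eqref{young2}. A $1$-fit of radius $1$ is an $\eta^{-1}$-fit of radius $\eta$, so Lemma \ref{fits} gives $|q|\le C\eta^{-1/2}$. Then \eqref{Fineq} gives $2\gamma\le C\eta$.

Hence, for all small $\eta$,
$$E_s(Y_0)+v(0,s)-v(0,s-\eta)\le F(s)\le\mu(s).$$
Let $\eta\to0$, and then $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gapfit}]
We first show that there is an absolute constant $K\ge1$ such that
\begin{equation}\label{half}
\Lambda(R)\le R^{1/4}\ \mbox{ for }R\ge1\quad\mbox{and}\quad m(K)\le1/K\quad\Longrightarrow\quad\Lambda(1)\le1/2.
\end{equation}
Fix a point, make it the origin, and use the frame of a $1$-fit of radius $1$ there. By Lemma \ref{env} (iii), for each $t$ there is $p(t)$ with
$$|v(y,t)-v(0,t)-p(t)\cdot y|\le\frac{5+|y|^2}K\quad\mbox{for all }y,$$
and $|p(0)|\le C$. By Lemma \ref{fits} (iii), the fits at the points $(y,0)$ give $|v(y,t)-v(y,0)|\le C(1+|y|)^{1/2}$ for $|t|\le1$. Taking $|y|=\sqrt K$, we find that $|p(t)-p(0)|\le CK^{-1/4}$ for $|t|\le1$.

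Change frame by $(p(0),0)$, and then put $f(t)=v(0,t)$. With $\gamma=CK^{-1/4}$ we obtain
$$|v(y,t)-f(t)|\le\gamma(1+|y|^2)\quad\mbox{for }|t|\le1.$$
Choose $K$ so that $\gamma\le1/6$. The convex function $g$ of Lemma \ref{convex}, based at $(0,-1)$, satisfies $f(\ell-1)\le g(\ell)\le f(\ell-1)+\gamma$ for $0\le\ell\le2$. So $f$ exceeds its chord over $[-1,1]$ by at most $\gamma$. The concave function based at $(0,1)$ gives the opposite bound.

If $a$ is the slope of the chord, then $|f(t)-at|\le2\gamma$ on $[-1,1]$. Hence $(0,a)$ is a $3\gamma$-fit of radius $1$. This proves \eqref{half}.

Now fix $R_0>0$ and let $A=\sup_{R\ge R_0}\Lambda(R)/\max\{1,R^\beta\}$, which is finite. Suppose that $A>K^3$. For $R\ge R_0$, scale by $(\lz,R)$ with $\lz=A\max\{1,R^\beta\}$. The hypotheses of \eqref{half} then hold, so $\Lambda(R)\le\lz/2$. This gives $A\le A/2$, which is absurd. So we may take $C_0=K^3$.
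\end{proof}

Lemma \ref{drop} needs two further facts. Observe that \eqref{norm} is preserved under scaling by $(1,r)$ when $r\le1$.

\begin{lem}\label{local}
There is an absolute constant $\kappa\in(0,1)$ such that, under \eqref{norm}, the following holds. If $Y_0$ has a $(\kappa/16)$-fit of radius $r\le1$, then $E_s(Y_0)\le s/2$ for all $s\le\kappa r$.
\end{lem}

\begin{proof}
We may take $r=1$ and $Y_0=(0,s)$, and work in the frame of the fit. Then
\begin{equation}\label{top}
|v(y,t)|\le\frac\kappa{16}+\frac{|y|^2}4\quad\mbox{for }0\le t\le1.
\end{equation}
For $0<\tau\le\kappa$ put $\rho=\tau^2/\sqrt\kappa$ and $L=\log(1/\tau)$, so that $\tau^2\le\rho\le\tau^{3/2}$. Define
$$\varphi=\frac{|b|^2}{2\rho}+\frac{\tau|y|^2}\kappa+\frac\tau2-\frac{\tau^{3/2}}{4\sqrt\kappa},\qquad\Psi=W_\tau(y,\tau)-v(y-b,\tau)-\varphi.$$
If $E_s(Y_0)>s/2$, then $\Psi(0,0,s)>0$.

Let $(p,a)$ be a $C_0$-fit of radius $\rho$ at $(y,\tau)$. By Lemma \ref{fits} (iii), $|p|\le C(L+|y|)$. By \eqref{fit},
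\begin{equation}\label{bb}
v(y,\tau)-v(y-b,\tau)-\frac{|b|^2}{2\rho}\le C_0\rho+p\cdot b-\frac{|b|^2}{4\rho}\le C\rho(L^2+|y|^2).
\end{equation}
For small $\kappa$ it follows that
$$\Psi\le E_\tau(y,\tau)-\frac\tau8-\frac{3\tau|y|^2}{4\kappa}.$$
Since $E_\tau\le\tau$, we have $|y|^2\le2\kappa$ and $\Psi\le\tau$ wherever $\Psi>0$. By \eqref{top}, $E_\kappa(y,\kappa)\le\kappa/8+|y|^2/2$, so $\Psi\le0$ at $\tau=\kappa$. Hence $\Psi$ has a positive maximum at a point with $0<\tau<\kappa$.

At this point the left side of \eqref{bb} is nonnegative, as we see by comparing with $b=0$. So $|b|\le CL\rho$. In the notation of Lemma \ref{maxp}, with $\eta=0$,
$$|\dot b|=\frac{2\tau|y|}\kappa\le\frac{C\tau}{\sqrt\kappa},\qquad|\dot y|=\Big|\dot b+\frac b\rho\Big|\le CL.$$
That lemma gives
\begin{align*}
0&\le\sqrt\kappa\Big(\frac{|\dot b|^2}{\tau^2}-\frac{4b\cdot\dot b}{\tau^3}+\frac{3|b|^2}{\tau^4}\Big)+\frac{2\tau|\dot y|^2+4y\cdot\dot y}\kappa-\frac3{16\sqrt{\kappa\tau}}\\
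&\le\frac1{\sqrt\kappa}\Big(C\log^2(1/\tau)-\frac3{16\sqrt\tau}\Big).
\end{align*}
If $\kappa$ is small, this is false for every $\tau\le\kappa$.
\end{proof}

The next lemma is a quantitative form of the rigidity argument of \cite{ce}.

\begin{lem}\label{rigid}
There are absolute constants $\sigma,c_0\in(0,1/2)$ such that, under \eqref{norm}, the following holds. If $r\le1$ and $S^\pm_r(X)-S^\pm_{\sigma r}(X)\le c_0$ for both signs, then $X$ has a $(\kappa/16)$-fit of radius $\sigma r/4$.
\end{lem}

\begin{proof}
Take $r=1$ and $X=0$, and use the frame of a $C_0$-fit of radius $1$ at $0$. Let $X'$ and $X''$ be points with $|x|\le C$ and $|t|\le2$, at distance $d\le1$. A fit of radius $d$ and Lemma \ref{fits} (iii) give
$$|v(X')-v(X'')|\le Cd\log^2(2/d)\le Cd^{1/2}.$$
For $|X'|\le1$, the extremal velocities for $S_1^\pm(X')$ are bounded by $C$. Therefore
\begin{equation}\label{holder}
|S_1^\pm(X')-S_1^\pm(0)|\le C|X'|^{1/2}\quad\mbox{for }|X'|\le1.
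\end{equation}

Let $k^\pm=S^\pm_\sigma(0)$, with extremal velocities $q^\pm$, and put $Y^\pm=\pm\sigma(q^\pm,1)$. Then $v(Y^\pm)=\pm\sigma(k^\pm+|q^\pm|^2/2)$. By Lemma \ref{fits}, $|Y^\pm|\le C\sigma\log(1/\sigma)$. So \eqref{holder} gives $S_1^\pm(Y^\mp)\le k^\pm+\gamma$, where $\gamma=c_0+C\sigma^{1/4}$. By the monotonicity of the slopes,
\begin{align}
v(y,t)&\le v(Y^-)+(k^++\gamma)(\sigma+t)+\frac{|y+\sigma q^-|^2}{2(\sigma+t)},&&-\sigma<t\le\sigma,\label{up}\\
v(y,t)&\ge v(Y^+)-(k^-+\gamma)(\sigma-t)-\frac{|y-\sigma q^+|^2}{2(\sigma-t)},&&-\sigma\le t<\sigma.\label{down}
\end{align}
At the origin these give $|k^+-k^-|\le\gamma$. At $Y^+$, \eqref{up} then gives $|q^+-q^-|^2\le12\gamma$.

Change frame so that $(q^-,k^-)=(0,0)$; the form of \eqref{up} and \eqref{down} is unchanged. They now yield
$$|v(y,t)|\le C\gamma\sigma+\frac{|y|^2}\sigma\quad\mbox{for }|t|\le\sigma/4.$$
This is a $C\gamma$-fit of radius $\sigma/4$. Choose $\sigma$ and $c_0$ so that $C\gamma\le\kappa/16$.
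\end{proof}

\begin{proof}[Proof of Lemma \ref{drop}]
Let $r\le1$ with $\kappa\sigma r/4\ge s$. By Lemmas \ref{local} and \ref{rigid}, $S^\pm_r(Y)-S^\pm_{\sigma r}(Y)>c_0$ for at least one sign. Summing over such $r$ of the form $\sigma^j$, and using monotonicity, we get
$$\big(S^+_1(Y)-S^+_s(Y)\big)+\big(S^-_1(Y)-S^-_s(Y)\big)\ge c\log(1/s)-C.$$
By Lemma \ref{fits} (i), $|S^+_r-S^-_r|\le2C_0$ for $r\le1$. The lemma follows.
\end{proof}

\section{Proofs of Theorem \ref{eps} and Theorem \ref{main2}: Part II}

Let $\beta$ be given by Theorem \ref{liou}, and put $\alpha=\beta/(2+\beta)$. From here on constants may depend on $H$ and $n$.

\begin{thm}\label{eps}
For each $e\in\mathcal R_H$ there are $\delta,r_*,C>0$ such that the following holds. If $u\in AM_H(B(0,1))$ and $|u(x)-e\cdot x|\le\delta$ in $B(0,1)$, then $\|u\|_{C^{1,\alpha}(B(0,r_*))}\le C$.
\end{thm}

Make a linear change of variables so that $D^2H(e)=I$. After a dilation, and after multiplying $u-e\cdot x$ by a cutoff, we may assume that
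$$u\in C(\rn)\cap AM_H(B(0,1)),\qquad|u(x)-e\cdot x|\le\delta\quad\mbox{on }\rn.$$
Fix $\rho_0>0$ such that $H$ is $C^2$ on $B(e,2\rho_0)$, with $\frac12I\le D^2H\le2I$ there. We call $p\in B(e,\rho_0)$ a \emph{$\lz$-slope of radius $r$ at $x$} if
\begin{equation}\label{slope}
|u(x+h)-u(x)-p\cdot h|\le\lz r+\frac{|h-\ell DH(p)|^2}{4r}\quad\mbox{for all }h\in\rn,\ |\ell|\le r.
\end{equation}

\begin{lem}\label{cone}
Let $p$ be a $\lz$-slope of radius $r$ at $x$, with $4\lz\le\rho_0^2$. Put $q=DH(p)$ and
$$V=\big\{h:\dist(h,[-rq,rq])<\sqrt\lz\,r\big\}.$$
Suppose that $u$ is an absolute minimizer near $x+\overline V$. Then, for $0<\ell\le r$ and $|z|\le\min\{\sqrt\lz\,r,\rho_0\ell/4\}$,
$$u(x+\ell q+z)-u(x)-p\cdot(\ell q+z)\le6\lz\ell+\frac{|z|^2}\ell.$$
\end{lem}

\begin{proof}
Put $\theta=\sqrt\lz$, $k=H(p)+6\lz$ and $\mathcal B(\zeta)=H(p+\zeta)-H(p)-q\cdot\zeta$. For $|\zeta|\le\rho_0$ we have $|\zeta|^2/4\le\mathcal B(\zeta)\le|\zeta|^2$. By convexity, $\mathcal B(\zeta)\ge\rho_0|\zeta|/4$ for $|\zeta|\ge\rho_0$.

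Let $h\in\partial V$. Write $h=\ell'q+\theta r\nu$, where $\ell'q$ is the nearest point of the segment and $|\nu|=1$. Then $\ell'\nu\cdot q=r|\nu\cdot q|$. The vector $\zeta=2\lz\nu/(\theta+|\nu\cdot q|)$ satisfies $|\zeta|\le2\theta$ and $|q\cdot\zeta|\le2\lz$, so $H(p+\zeta)\le k$. It also satisfies $\zeta\cdot h=2\lz r$. By \eqref{slope},
$$u(x+h)-u(x)\le p\cdot h+\tfrac54\lz r\le(p+\zeta)\cdot h\le C_k(h).$$
By Lemma \ref{basic} (i), $u(x+h)-u(x)\le C_k(h)$ for all $h\in\overline V$.

Finally, if $H(p+\zeta)\le k$, then
$$\zeta\cdot(\ell q+z)\le6\lz\ell-\ell\mathcal B(\zeta)+|\zeta||z|\le6\lz\ell+|z|^2/\ell.$$
This bounds $C_k(\ell q+z)-p\cdot(\ell q+z)$ as required.
\end{proof}

\begin{lem}\label{step}
There are $J\in\mathbb N$ and $\rho\in(0,\rho_0)$, depending on $H$ and $e$, with the following property. Let $r>0$, $0<\lz\le\rho^2$ and $u\in C(\rn)\cap AM_H(B(x_0,2^Jr))$. Suppose that, for $1\le j\le J$, every point of $B(x_0,2^Jr)$ has a $2^{j\beta}\lz$-slope of radius $2^jr$ that lies in $B(e,\rho)$. Then $x_0$ has a $\lz$-slope of radius $r$.
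\end{lem}

\begin{proof}
Suppose not, and take counterexamples with $J=i$ and $\rho=1/i$. We suppress the index $i$ from the data. Let $p_0$ be the given slope of radius $2r$ at $x_0$. Put $q_0=DH(p_0)$, $\theta=\sqrt\lz$ and $\pi(x,t)=\theta x+tq_0$, and define
$$v_i(X)=\frac{u(x_0+r\pi X)-u(x_0)-rp_0\cdot\pi X}{\lz r},\qquad X\in\rn\times\rr.$$

\noindent{\it Step 1. Bounds.}
For the given slope $p$ of radius $2^jr$ at $x_0+r\pi X$, set
$$P=\frac{p-p_0}\theta,\qquad T=\frac{(p-p_0)\cdot q_0}\lz,\qquad Q=\frac{DH(p)-q_0}\theta.$$
Since $D^2H(e)=I$, we have $|Q-P|\le o(1)|P|$ as $i\to\infty$. Inequality \eqref{slope} becomes
\begin{equation}\label{vi}
|v_i(X+(y,\ell))-v_i(X)-P\cdot y-T\ell|\le2^{j(1+\beta)}+\frac{|y-\ell Q|^2}{2^{j+2}},\qquad|\ell|\le2^j.
\end{equation}
For $X=0$ and $j=1$ we have $P=Q=0$ and $T=0$, so
\begin{equation}\label{vi0}
|v_i(y,\ell)|\le4+|y|^2/8\quad\mbox{for }|\ell|\le2.
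\end{equation}

If $v_i$ is bounded on $B(X,2)$, then testing \eqref{vi} with the increments $(y,0)$, $|y|\le1$, and $(0,1)$ bounds $P$, $Q$ and $T$. Applied at $X=0$, this gives $|v_i(y,\ell)|\le C_j+|y|^2/2^{j+1}$ for $|\ell|\le2^j$ and large $i$. Applied again, it shows that $P$, $Q$ and $T$ are bounded for each fixed $j$, locally uniformly in $X$.

Now apply Lemma \ref{cone} to the slope of radius $2r$, which is a $2\lz$-slope, with $r\ell$ in place of $\ell$ and $z=r\theta(y-\ell Q)$. For $X$ in a compact set we find $A$ such that, if $|y|\le1/A$ and $0<\ell\le1/A$, then
\begin{equation}\label{oneside}
v_i(X+(y,\ell))-v_i(X)\le A\big(\ell+|y|^2/\ell\big)
\end{equation}
as soon as $\theta\le\ell/A$.

\smallskip
\noindent{\it Step 2. The limit equation.}
Pass to a subsequence along which the graphs of $v_i$ converge locally in the Hausdorff sense. Let $v^*$ and $v_*$ be the upper and lower relaxed limits. They satisfy \eqref{subq}. Each of the values $v^*(X)$ and $v_*(X)$ is a limit of $v_i(X_i)$ along the whole subsequence, for some $X_i\to X$.

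Let $\phi$ touch $v_i$ from above at $X$. Since $v_i$ is constant along $\ker\pi=\rr(-q_0,\theta)$, the gradient $D\phi(X)$ is orthogonal to $\ker\pi$. Put $p=p_0+\theta D_x\phi(X)$ and $Q=(DH(p)-q_0)/\theta$, so that $\pi(Q,1)=DH(p)$. We claim that
$$D^2\phi(X)[(Q,1)]\ge0.$$
If $DH(p)=0$, this holds because $(Q,1)\in\ker\pi$. Otherwise, choose a linear right inverse $\iota$ of $\pi$ with $\iota DH(p)=(Q,1)$. Then $\phi(X+\iota\,\cdot)$ provides an upper test function for $u$ with gradient $p$, and Lemma \ref{basic} (iii) gives the claim.

As $i\to\infty$, $Q-D_x\phi(X)\to0$ uniformly for bounded $D_x\phi(X)$. So $v^*$ is a subsolution of \eqref{model}. In the same way, $v_*$ is a supersolution.

\smallskip
\noindent{\it Step 3. The limit is continuous.}
By \eqref{oneside},
$$v^*(X+(y,\ell))\le v_*(X)+A(\ell+|y|^2/\ell)$$
for small $|y|$ and small $\ell>0$, locally uniformly in $X$. Fix $X=(x,t)$ and a small $\ez>0$. Let $g$ be the concave function of Lemma \ref{convex} (i) for $v_*$, based at $(x,t+\ez)$. By lower semicontinuity, as $\ez\to0$,
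$$g(2\ez)\le2g(\ez)-g(0+)\le2v_*(X)-v_*(x,t+\ez)\le v_*(X)+o(1).$$
So there are $y_\ez$ with
$$v_*(x-y_\ez,t-\ez)+\frac{|y_\ez|^2}{4\ez}\le v_*(X)+o(1).$$
By \eqref{subq}, $y_\ez\to0$. Lower semicontinuity then forces $|y_\ez|^2/\ez\to0$. Hence
$$v^*(X)\le v_*(x-y_\ez,t-\ez)+A(\ez+|y_\ez|^2/\ez)\le v_*(X)+o(1).$$
Thus $v^*=v_*=:v$, and $v_i\to v$ locally uniformly.

\smallskip
\noindent{\it Step 4. Conclusion.}
Passing to the limit in \eqref{vi} gives $\Lambda(2^j)\le2^{j\beta}$ for all $j\ge1$. By Theorem \ref{liou}, $v(y,\ell)=P\cdot y+T\ell$ for some fixed $P$ and $T$.

Along a subsequence, the lines $\ker\pi$ converge to a line along which $v$ is constant. So the orthogonal projections $(P_i,T_i)$ of $(P,T)$ onto $(\ker\pi)^\perp$ converge to $(P,T)$. Put $p=p_0+\theta P_i$ and $Q_i=(DH(p)-q_0)/\theta$. Then $T_i=(p-p_0)\cdot q_0/\lz$, and $Q_i\to P$. For large $i$ we have
$$|v_i(y,\ell)-P_i\cdot y-T_i\ell|\le1+\frac{|y-\ell Q_i|^2}4\quad\mbox{for all }y\in\rn,\ |\ell|\le1.$$
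Indeed, outside a fixed ball in $y$ this follows from \eqref{vi0}, and inside it from uniform convergence. The inequality says that $p$ is a $\lz$-slope of radius $r$ at $x_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eps}]
Take $J$ and $\rho$ from Lemma \ref{step}. Put
$$r_k=2^{-k},\qquad\lz_k=\lz_0r_k^\beta,\qquad\Omega_k=B\big(0,\tfrac12+2^{J+1}r_k\big),$$
where $\lz_0>0$ is so small that $6\sum_k\sqrt{\lz_k}<\rho$. Let $2\delta=\lz_{J+3}r_{J+3}$. We claim that every $x\in\Omega_k$ has a $\lz_k$-slope $p_k(x)\in B(e,\rho)$ of radius $r_k$, and that
\begin{equation}\label{cauchy}
|p_k(x)-p_{k-1}(x)|\le6\sqrt{\lz_k}\quad\mbox{for }k\ge1.
\end{equation}
For $k\le J+3$ take $p_k=e$. Let $k>J+3$ and $x\in\Omega_k$. Then $B(x,2^Jr_k)\subset\Omega_{k-1}\subset B(0,1)$, and $\lz_{k-j}=2^{j\beta}\lz_k$. So Lemma \ref{step} and induction provide $p_k(x)$. Testing \eqref{slope} for $p_k$ and $p_{k-1}$ with $\ell=0$ and $|h|=\sqrt{\lz_k}\,r_k$ gives \eqref{cauchy}. This in turn keeps $p_k(x)$ in $B(e,\rho)$, and the claim follows.

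For $x\in B(0,1/2)$, the slopes $p_k(x)$ converge to some $p(x)$, and $|p_k(x)-p(x)|\le C\sqrt{\lz_k}$. Put $d_k=\sqrt{\lz_k}\,r_k$, so that $\sqrt{\lz_k}\le Cd_k^\alpha$. For $d_{k+1}\le|h|\le d_k$, \eqref{slope} gives
$$|u(x+h)-u(x)-p(x)\cdot h|\le C\sqrt{\lz_k}\,d_k\le C|h|^{1+\alpha}.$$
Since this holds at every $x\in B(0,1/2)$, the $C^{1,\alpha}$ bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion is Theorem \ref{eps}, applied to a rescaling in \eqref{blow}.

Assume next that $\mathcal R_H\supset\rn\setminus\{p_*\}$. Let $u_j\to u$ locally uniformly in $AM_H(\Omega)$, let $x\in\Omega$, and pick $e\in\mathscr Du(x)$. Given $\delta>0$, there is $r>0$ such that $u$, and $u_j$ for large $j$, are within $\delta r$ of $u(x)+e\cdot(\,\cdot-x)$ on $B(x,r)$. There are two cases.

If $e\ne p_*$, then Theorem \ref{eps} bounds these functions in $C^{1,\alpha}$ on a fixed neighborhood of $x$.

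If $e=p_*$, fix $k>\min H$. Then $C_k(h)\ge p_*\cdot h+c_k|h|$ for some $c_k>0$. Take $\delta=c_k/8$, and apply Lemma \ref{basic} (i) on the balls $B(z,r/4)$ with $z\in B(x,r/2)$. It shows that all blow-up slopes of $u$ and $u_j$ at such $z$ lie in $\{H\le k\}$. This set shrinks to $\{p_*\}$ as $k\downarrow\min H$.

In both cases $u$ is differentiable at $x$. So all absolute minimizers are differentiable everywhere, and the two cases also show that
\begin{equation}\label{conv}
Du_j(x_j)\to Du(x)\quad\mbox{whenever }x_j\to x.
\end{equation}
Taking $u_j=u$ gives ({\bf C}).

For ({\bf D}), Lemma \ref{basic} (ii) provides $R_j\to\infty$ such that $u_j(x)=u(R_jx)/R_j$ converges locally uniformly to an absolute minimizer $u_\infty$. By \eqref{conv}, $Du(x)=Du_j(x/R_j)\to Du_\infty(0)$ for every $x$. Hence $Du$ is constant.

For ({\bf E}), the set $\mathcal K=\{u\in AM_H(B(0,1)):|u|\le M\}$ is compact under locally uniform convergence. By the first case above, each $(u,x)\in\mathcal K\times\overline{B(0,1/2)}$ has a neighborhood on which a uniform $C^{1,\alpha}$ bound holds. A finite cover completes the proof.
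\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor1} and \ref{cor2}]
For Corollary \ref{cor1}, replace the norm by its square $H$. This function satisfies ({\bf A}). In the three cases we have, respectively, $H\in C^{1,1}(\rn)$, $\mathcal R_H\supset\rn\setminus\{0\}$ and $\mathcal R_H=\rn$.

For Corollary \ref{cor2}, use $H(p)=\sum_i|p_i|^\sigma$. It satisfies ({\bf A}), and $\mathcal R_H$ contains every vector with no zero coordinate. If $\sigma\ge2$, then $H\in C^2$, so ({\bf A1}) holds. If $3/2<\sigma<2$, take
$$G(z)=\frac1k\sum_i|z_i|^k,\qquad k=1+\frac1{2\sigma-3}>2.$$
Then $D^2G(z)$ is diagonal, with entries $(k-1)|p_i'|^{4-2\sigma}$, where $p'=DG(z)$. These entries vanish when $p_i'=0$. When $p_i'\ne0$, we have
$$|H_{p_i}(p)-H_{p_i}(p')|\le C|p_i'|^{\sigma-2}|p_i-p_i'|.$$
So ({\bf A1}) holds in this case too, and Theorem \ref{main1} applies.
\end{proof}

\begin{thebibliography}{99}

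\bibitem{all} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.

\bibitem{acjs} S. N. Armstrong, M. G. Crandall, V. Julin and C. K. Smart, \emph{Convexity criteria and uniqueness of absolutely minimizing functions}, Arch. Ration. Mech. Anal. 200 (2011), 405--443.

\bibitem{a65} G. Aronsson, \emph{Minimization problems for the functional $\sup_xF(x,f(x),f'(x))$}, Ark. Mat. 6 (1965), 33--53.

\bibitem{a67} G. Aronsson, \emph{Extension of functions satisfying Lipschitz conditions}, Ark. Mat. 6 (1967), 551--561.

\bibitem{a84} G. Aronsson, \emph{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984), 133--151.

\bibitem{ce} M. G. Crandall and L. C. Evans, \emph{A remark on infinity harmonic functions}, Electron. J. Differ. Equ. Conf. 6 (2001), 123--129.

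\bibitem{ceg} M. G. Crandall, L. C. Evans and R. F. Gariepy, \emph{Optimal Lipschitz extensions and the infinity Laplacian}, Calc. Var. Partial Differential Equations 13 (2001), 123--139.

\bibitem{cil} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{es08} L. C. Evans and O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008), 325--347.

\bibitem{es11} L. C. Evans and C. K. Smart, \emph{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations 42 (2011), 289--299.

\bibitem{fmz} P. Fa, Q. Miao and Y. Zhou, \emph{Everywhere differentiability of absolute minimizers for locally strongly convex and concave Hamiltonian $H(p)\in C^0(\rn)$ with $n\ge3$}, arXiv:1901.10174.

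\bibitem{fwz} P. Fa, C. Wang and Y. Zhou, \emph{Regularity of absolute minimizers for continuous convex Hamiltonians}, J. Differential Equations 274 (2021); arXiv:1901.02379.

\bibitem{il} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{j} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Ration. Mech. Anal. 123 (1993), 51--74.

\bibitem{o} OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, October 2026, github.com/openai/math.

\bibitem{s} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005), 351--361.

\bibitem{wy} C. Wang and Y. Yu, \emph{$C^1$-regularity of the Aronsson equation in $\rr^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 659--678.

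\bibitem{xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
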